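\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Controllability for the Stefan problem]{Exact controllability to trajectories for the multidimensional Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Stefan problem with surface tension, with one or two phases and in any dimension $N\ge2$, is locally exactly controllable to every smooth trajectory, in any time. A heat source acting on a small part of each component of the conducting region prescribes both the final temperature and the final interface. The main tool is a Carleman inequality in which the conditions on the interface enter only through a regularity estimate. We also show that the one-phase problem loses this property when surface tension is removed.

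\medskip
\noindent\textsc{R\'esum\'e.} Nous \'etablissons la contr\^olabilit\'e exacte locale aux trajectoires r\'eguli\`eres du probl\`eme de Stefan avec tension superficielle, \`a une ou deux phases, en toute dimension $N\ge 2$ et en temps quelconque. Sans tension superficielle, cette propri\'et\'e est fausse pour le probl\`eme \`a une phase.
\end{abstract}

\maketitle

\section{Introduction and main results}

Fix $N\geq2$, a bounded connected open set $\Omega\subset\R^N$ of class $C^\infty$, a nonempty open set $\omega\subset\Omega$ and $T>0$. At each time, an interface $\Gamma(t)$ splits $\Omega$ into two phases: $\Gamma(t)$ is the boundary of a regular open set $\Omega_-(t)\subset\subset\Omega$, possibly disconnected, and $\Omega_+(t)=\Omega\setminus\overline{\Omega_-(t)}$. We write $\nu$ for the outward normal to $\Omega_-(t)$, $\kappa=\operatorname{div}_{\Gamma(t)}\nu$ for the curvature and $V$ for the velocity of $\Gamma(t)$ in the direction $\nu$.

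Heat is conducted in a region $D(t)$, which is either $\Omega_-(t)\cup\Omega_+(t)$ (two-phase problem) or one of the sets $\Omega_\pm(t)$ (one-phase problem). The symbol $\pm$ will run over the phases contained in $D(t)$, and conditions on $\partial\Omega$ are dropped when $D(t)=\Omega_-(t)$. The heat capacity $c$ and the conductivity $k$ are positive constants in each phase. If $n$ is the outward normal to a phase and $\theta_\pm$ is the restriction of $\theta$ to $\Omega_\pm(t)$, we set
$$
J\theta=\sum_\pm k_\pm\partial_n\theta_\pm\quad\text{on }\Gamma(t).
$$
The controlled Stefan problem reads
\begin{equation}\label{stefan}
\left|\begin{array}{ll}
c\theta_t-k\Delta\theta=v1_\omega&\text{in } D(t),\\
V=J\theta&\text{on }\Gamma(t),\\
\theta_\pm=-\sigma\kappa&\text{on }\Gamma(t),\\
\partial_n\theta=0&\text{on }\partial\Omega,\\
\theta(0)=\theta_0,\quad\Gamma(0)=\Gamma_0,&
\end{array}\right.
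\end{equation}
where $v$ is the control and $\sigma\ge0$ is the surface tension. The unknowns are the temperature $\theta$ and the interface.

System \eqref{stefan} is the basic model of melting and solidification. Its second line is the balance of latent heat and its third line is the Gibbs--Thomson law; $\sigma=0$ gives the classical Stefan problem. When $D(t)=\Omega_-(t)$, one may think of $-\theta$ as the temperature of a drop of water inside a block of ice. For the Cauchy problem we refer to \cite{Ha,EPS}. We call a solution \emph{classical} if it has two continuous derivatives in space and one in time, up to the boundary of each phase, and likewise for the interface.

A \emph{trajectory} is a solution $(\hat\theta,\hat\Gamma)$ on $[0,T]$ with $v=0$ which is $C^\infty$ in the same sense. Given initial data close to those of a trajectory, we look for a control such that
\begin{equation}\label{goal}
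\Gamma(T)=\hat\Gamma(T),\qquad\theta(T)=\hat\theta(T).
\end{equation}

\begin{remark}
Finitely many spheres of radius $R$ bounding disjoint closed balls, together with $\hat\theta\equiv-\sigma(N-1)/R$, form a trajectory. So \eqref{goal} includes the problem of reaching such an equilibrium, stable or not, in finite time.
\end{remark}

We first pass to a fixed domain, following Hanzawa \cite{Ha}. Put $\Gamma=\hat\Gamma(0)$, $D=\hat D(0)$, $Q=D\times(0,T)$ and $\Sigma=\Gamma\times(0,T)$. Function spaces on $D$ or $\overline D$ are understood phase by phase. We assume that
\begin{equation}\label{geom}
\omega\text{ meets every connected component of }D,
\end{equation}
and we choose open sets $\omega_0\subset\subset\omega_1\subset\subset\omega\cap D$ with the same property. We fix a tubular neighborhood of $\Gamma$, the \emph{collar}, at positive distance from $\omega_1\cup\partial\Omega$. In it, $d$ is the signed distance to $\Gamma$ and $\pi$ is the projection onto $\Gamma$. Let $X=\zeta(d)\,\nu\circ\pi$, where the cut-off $\zeta$ equals $1$ near $0$ and makes $X$ compactly supported in the collar. For a uniformly small function $h$ on $\Sigma$,
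$$
\Phi_h=\mathrm{id}+(h\circ\pi)X
$$
is at each time a diffeomorphism of $\overline\Omega$, which maps $\Gamma$ onto $\Gamma_h=\{y+h\nu(y):y\in\Gamma\}$. Let $g_h$ be the pull-back of the Euclidean metric by $\Phi_h$, and let $\nu_h$, $\kappa_h$, $J_h$ be the normal, the curvature and the flux operator of $\Gamma_h$, transported to $\Gamma$. With $\Theta=\theta\circ\Phi_h$, the first three lines of \eqref{stefan} become $\cF(\Theta,h)=(v,0,0)$ for controls supported in $\omega_1$, where
\begin{equation}\label{defF}
\begin{aligned}
\cF_1&=c\bigl(\Theta_t-((\Phi_h')^{-1}\partial_t\Phi_h)\cdot\nabla\Theta\bigr)-k\Delta_{g_h}\Theta,\\
\cF_2&=(\nu\cdot\nu_h)h_t-J_h\Theta,\qquad\qquad \cF_3^\pm=\Theta_\pm+\sigma\kappa_h,
\end{aligned}
\end{equation}
and $\Phi_h'$ is the Jacobian matrix.

Let $m$ be the smallest integer with $4m>N+2$, so that $m=2$ if $N=2,3$. Consider smooth initial data with $\Gamma_0=\Gamma_{h_0}$ and $\Theta_0=\theta_0\circ\Phi_{h_0}$. The equations $\cF_1=0$, $\cF_2=0$ determine recursively the time derivatives $(\Theta_j,h_j)$ at $t=0$ of a formal solution. As usual, the data are called \emph{compatible} if the conditions $\cF_3^\pm=0$ and $\partial_n\Theta|_{\partial\Omega}=0$, differentiated $j$ times in $t$, hold at $t=0$ for $0\le j\le m$. Any state of a smooth uncontrolled solution is compatible.

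Our main result is the following.

\begin{theorem}\label{main}
Let $\sigma>0$, let $(\hat\theta,\hat\Gamma)$ be a trajectory of the one-phase or of the two-phase problem, and assume \eqref{geom}. There are an integer $K=K(N)$ and $\delta>0$ such that, for all compatible data with
\begin{equation}\label{small}
\|\Theta_0-\hat\theta(0)\|_{C^K(\overline D)}+\|h_0\|_{C^K(\Gamma)}\le\delta,
\end{equation}
there exist a continuous control $v$, supported in $\omega_1\times[0,T]$, and a classical solution of \eqref{stefan} satisfying \eqref{goal}. The control and the distance from this solution to the trajectory tend uniformly to zero with the left-hand side of \eqref{small}.
\end{theorem}

The assumption $\sigma>0$ cannot be dropped.

\begin{theorem}\label{negative}
Let $\sigma=0$, let $(\hat\theta,\hat\Gamma)$ be a trajectory of the one-phase problem, and let $\omega\subset\subset D$. There is $\psi\in C_c^\infty(D)$ with the following property. Let $\varepsilon\ne0$ and consider a classical solution of \eqref{stefan}, for any control, with $\theta_0=\hat\theta(0)+\varepsilon\psi$ and $\Gamma_0=\hat\Gamma(0)$. If some nonempty open subset of $\Omega$ is disjoint from $D(t)\cup\hat D(t)$ for all $t\in[0,T]$, then \eqref{goal} fails.
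\end{theorem}

These data are compatible, since $\psi$ vanishes near $\partial D$. When $D(t)=\Omega_-(t)$, the last assumption always holds (take a thin layer along $\partial\Omega$), so that neither a long time nor a large control helps. For a drop, therefore, local exact controllability to trajectories from a set $\omega\subset\subset D$ satisfying \eqref{geom} holds if and only if $\sigma>0$. When $D(t)=\Omega_+(t)$, the assumption holds for instance if $T$ is small and $\Gamma(t)$ stays near $\hat\Gamma(t)$.

Until the end of Section \ref{sec4}, and in the Appendix, $\sigma>0$. A trajectory, once reached, can be followed with $v=0$. We may thus shorten $T$ and assume that $\hat\Gamma(t)=\Gamma_{\hat h(t)}$ with $\hat h$ small. We set $\hat\Theta=\hat\theta\circ\Phi_{\hat h}$ and $g=g_{\hat h}$. On $Q$ and $\Sigma$, the normal $n$, the operator $J$ and the measures refer to the time-dependent metric $g$. Let $\Delta_\Gamma$ be the Laplace--Beltrami operator induced by $g$ on $\Gamma$, and
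$$
\Lambda=1-\sigma\Delta_\Gamma .
$$
In suitable unknowns (Lemma \ref{linearization}), the linearization of \eqref{stefan} around the trajectory is
\begin{equation}\label{lin}
\left|\begin{array}{ll}
\cL u:=cu_t-k\Delta_gu+b\cdot\nabla u=f&\text{in }Q,\\
z_t-Ju+Bz=p&\text{on }\Sigma,\\
u_\pm+\Lambda z+a_\pm z=q_\pm&\text{on }\Sigma,\\
\partial_nu=0&\text{on }\partial\Omega\times(0,T),\\
u(0)=0,\quad z(0)=0.&
\end{array}\right.
\end{equation}
All coefficients are smooth in each phase, $b$ is supported in the collar and $B$ is a first order tangential operator. We abbreviate \eqref{lin} as $\cA(u,z)=(f,p,q)$. The adjoint system is
\begin{equation}\label{adj}
\left|\begin{array}{ll}
\cL^*\varphi:=-c\varphi_t-k\Delta_g\varphi-b\cdot\nabla\varphi+b_0\varphi=f_1&\text{in }Q,\\
\cB\varphi:=\varphi_t-B'\varphi-\sum_\pm(\Lambda+a_\pm)N_\pm\varphi=f_2&\text{on }\Sigma,\\
\varphi_+=\varphi_-\quad\text{(if there are two phases)}&\text{on }\Sigma,\\
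\partial_n\varphi=0&\text{on }\partial\Omega\times(0,T).
\end{array}\right.
\end{equation}
Here $\cL^*$ and $-\partial_t+B'$ are the formal adjoints of $\cL$ and $\partial_t+B$, and $N_\pm\varphi=(k\partial_n\varphi+g(b,n)\varphi)_\pm$. We write $\cA^*\varphi=(\cL^*\varphi,\cB\varphi)$. When $\varphi(T)=0$, Green's formula gives
\begin{equation}\label{green}
\iint_Qu\,\cL^*\varphi+\iint_\Sigma z\,\cB\varphi=\iint_Qf\varphi-\iint_\Sigma p\varphi-\sum_\pm\iint_\Sigma q_\pm N_\pm\varphi .
\end{equation}

\begin{remark}
Some condition like \eqref{geom} is needed for the linearized two-phase system. Take the equilibrium $\Omega_-=\{|x|<R\}$ and $\omega\subset\Omega_+$. For $q=0$, the trace $u_-=\sigma(\Delta_\Gamma+(N-1)R^{-2})z$ is orthogonal to $x_1$ on $\Gamma$. Hence the component of $u_-$ along a Dirichlet eigenfunction of the ball of the form $x_1\phi(|x|)$ solves a homogeneous linear differential equation, whatever the control. We do not know whether the nonlinear terms can remove this obstruction.
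\end{remark}

Most earlier work on the controllability of Stefan problems concerns $N=1$ and $\sigma=0$. The temperature is driven to zero in \cite{FLM}, two phases are treated in \cite{AFLS}, and local exact controllability to trajectories of the one-phase problem is obtained in \cite{BFS} with a boundary control. For planar star-shaped domains, \cite{DF} controls the temperature but not the interface. The closest result known to us is due to Geshkovski and Maity \cite{GM}. They prove local null controllability of the one-phase problem with $\sigma>0$ near a flat interface at rest, in a two-dimensional periodic strip. Their proof uses Fourier series along the interface and the spectrum of each mode, so it depends on the product geometry and on the stationary target. To our knowledge, curved interfaces, nonstationary targets and two phases had remained open for $N\ge2$, as had the case $N\geq 3$. Theorem \ref{main} covers all of these in a bounded container. Theorem \ref{negative} shows that the classical problem behaves differently for $N\ge2$ and for $N=1$.

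The difficulty in observing \eqref{adj} lies in the condition on $\Sigma$, whose principal part $\varphi_t+\sigma\Delta_\Gamma J\varphi$ is dynamic and of third order. We handle it with an idea used by Chaves-Silva and Guerrero \cite[Appendix B]{CSG} for a chemotaxis-fluid model, and earlier in \cite{CoG,CaG}. One applies a Carleman inequality for the heat operator without using any boundary condition. On the boundary the weight is minimal and depends on time only. The resulting errors can therefore be estimated by the regularity theory of the original system, multiplied by that function of time. In \cite{CSG} they are then absorbed by comparing powers of the large parameter. Our errors exceed the left-hand side by a power of this parameter. We recover the loss by showing that the solution cannot concentrate in a thin boundary layer, outside of which the weight exceeds its minimum by more than any power.

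We prove the Carleman inequality in Section \ref{sec2} and control the linear system in Section \ref{sec3}. Sections \ref{sec4} and \ref{sec5} contain the proofs of Theorems \ref{main} and \ref{negative}. The regularity theory of \eqref{lin} and \eqref{adj} is given in the Appendix.

\section{Carleman inequality}\label{sec2}

By \cite{FI}, on the closure of each component of $D$ there is a $C^2$ function $\eta$, with maximum $1$, such that
$$
\eta>0\ \text{in }D,\qquad\eta=0\ \text{on }\partial D,\qquad|\nabla\eta|>0\ \text{in }\overline D\setminus\omega_0 .
$$
Note that $\partial D$ contains $\Gamma$. Let $\ell\in C^\infty([0,T])$ be positive in $(0,T)$, equal to $t$ on $[0,T/4]$ and to $T-t$ on $[3T/4,T]$. We fix $\lambda\ge\max(\lambda_0,\log9)$, with $\lambda_0$ from Lemma \ref{classical}, and define for $s\geq1$
\begin{equation}\label{weights}
\alpha(x,t)=\frac{e^{\lambda\eta(x)}-e^{2\lambda}}{\ell(t)^4},\qquad\tau(t)=\frac{s}{\ell(t)^4},\qquad\rho(t)=\min_xe^{s\alpha}=e^{-(e^{2\lambda}-1)\tau}.
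\end{equation}
Then $\min\tau\to\infty$ as $s\to\infty$, and $|\tau'|\le C\tau^{5/4}$ with $C$ independent of $s$. Moreover,
\begin{equation}\label{compare}
\rho\,e^{\tau\eta}\le e^{s\alpha}\le\rho\,e^{\lambda e^\lambda\tau\eta},\qquad e^{s\alpha}\le\rho^{9/10}.
\end{equation}

Let $\cH=L^2(D)\times H^{-1}(\Gamma)$. Let $\mathcal V$ be the space of $\varphi\in H^1(D)$ whose two traces on $\Gamma$, if there are two, coincide. It is densely embedded in $\cH$ by $\varphi\mapsto(\varphi,\varphi|_\Gamma)$. We study \eqref{adj} in
\begin{align*}
\cW=\bigl\{\varphi\in L^2(0,T;\mathcal V\cap H^2(D))\cap H^1(0,T;\cH):\ &J\varphi\in L^2(0,T;H^1(\Gamma)),\\
&\partial_n\varphi=0\text{ on }\partial\Omega\bigr\},
\end{align*}
with its natural norm. We shorten $L^2(0,T;\cH)$ to $L^2(\cH)$, and similarly for other spaces. By Lemma \ref{base}, $\cA^*$ maps $\{\varphi\in\cW:\varphi(T)=0\}$ onto $L^2(\cH)$, and
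\begin{equation}\label{reg}
\|\varphi\|_{L^2(H^2(D))}\le C\|\cA^*\varphi\|_{L^2(\cH)}\qquad\text{if }\varphi\in\cW,\ \varphi(T)=0 .
\end{equation}

\begin{theorem}\label{carleman}
There exist $s_0$ and $C$ such that, for all $s\ge s_0$ and $\varphi\in\cW$,
\begin{multline}\label{carl}
\|e^{s\alpha}\varphi\|_{L^2(Q)}+\|\tau^2\rho\varphi\|_{L^2(H^2(D))}\\
\le C\Bigl(\|\tau^{3/2}e^{s\alpha}\varphi\|_{L^2(\omega_0\times(0,T))}+\|e^{s\alpha}\cL^*\varphi\|_{L^2(Q)}+\|\tau^2\rho\,\cA^*\varphi\|_{L^2(\cH)}\Bigr).
\end{multline}
\end{theorem}

The proof has three steps. The first ignores the boundary conditions and produces an error with the weight $\rho$. The second lowers the order of this error by means of \eqref{reg}. The third absorbs it.

\begin{proof}
Let $S$ be the sum in parentheses in \eqref{carl} and let $I=\|\tau^2\rho\varphi\|_{L^2(H^2(D))}$, which is finite. We take $s$ so large that $\tau\ge1$. Constants are independent of $s$.

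\medskip
\textbf{Step 1.} \textit{An estimate without boundary conditions.}

Let $\chi_0$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and put $\chi=\chi_0(\tau\eta)$. Both $(1-\chi)\varphi$ and $[\cL^*,\chi]\varphi$ are supported in $\{\tau\eta\le2\}$. On this set $e^{s\alpha}\le C\rho$ by \eqref{compare}, and
$$
|\chi_t|\le C\tau^{1/4},\qquad|\nabla\chi|\le C\tau,\qquad|\nabla^2\chi|\le C\tau^2 .
$$
Hence
$$
\|e^{s\alpha}(1-\chi)\varphi\|_{L^2(Q)}+\|e^{s\alpha}[\cL^*,\chi]\varphi\|_{L^2(Q)}\le CI .
$$
We apply Lemma \ref{classical} to $\chi\varphi$ in each component of $D$. (One first cuts off near $t=0$ and $t=T$; the additional terms vanish in the limit because $e^{s\alpha}$ decays exponentially.) This gives
\begin{equation}\label{step1}
\|e^{s\alpha}\varphi\|_{L^2(Q)}\le C(S+I).
\end{equation}

\textbf{Step 2.} \textit{Regularity estimate.}

The function $\tau^2\rho$ depends on time only, is smooth on $[0,T]$ and vanishes at $T$. Thus \eqref{reg} applies to $\tau^2\rho\varphi$. We have
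$$
\cA^*(\tau^2\rho\varphi)=\tau^2\rho\,\cA^*\varphi+(\tau^2\rho)'(-c\varphi,\varphi|_\Gamma),\qquad|(\tau^2\rho)'|\le C\tau^{5/4}\,\tau^2\rho .
$$
From $\|\varphi\|_{L^2(\Gamma)}^2\le C\|\varphi\|_{L^2(D)}\|\varphi\|_{H^1(D)}$, interpolation and Young's inequality, we get for any $\epsilon>0$
$$
\tau^{5/4}\|\varphi\|_\cH\le C\bigl(\tau^{5/3}\|\varphi\|_{L^2(D)}\bigr)^{3/4}\|\varphi\|_{H^2(D)}^{1/4}\le\epsilon\|\varphi\|_{H^2(D)}+C_\epsilon\tau^{5/3}\|\varphi\|_{L^2(D)} .
$$
Choosing $\epsilon$ small, we obtain
\begin{equation}\label{step2}
I\le CS+C\|\tau^{11/3}\rho\varphi\|_{L^2(Q)} .
\end{equation}

\textbf{Step 3.} \textit{Estimate in the boundary layer.}

A function of one variable satisfies
$$
\|y\|_{L^2(0,r)}\le C\|y\|_{L^2(r,2r)}+Cr^2\|y''\|_{L^2(0,2r)},
$$
as one sees by scaling from $r=1$. We use this along the normals to $\partial D$. Since $\eta\ge C^{-1}\operatorname{dist}(\cdot,\partial D)$, it follows that, for small $r$,
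$$
\|\varphi\|_{L^2(D)}\le C\|\varphi\|_{L^2(\{\eta\ge r\})}+Cr^2\|\varphi\|_{H^2(D)} .
$$
At time $t$ we take $r=\tau(t)^{-7/8}$. On $\{\eta\ge r\}$, \eqref{compare} gives $\rho\le e^{-\tau^{1/8}}e^{s\alpha}$. Since $\frac{11}3-\frac74=2-\frac1{12}$,
\begin{equation}\label{step3}
\|\tau^{11/3}\rho\varphi\|_{L^2(Q)}\le C\sup_t\bigl(\tau^{11/3}e^{-\tau^{1/8}}\bigr)\|e^{s\alpha}\varphi\|_{L^2(Q)}+C\sup_t\bigl(\tau^{-1/12}\bigr)I .
\end{equation}
Both suprema tend to zero as $s\to\infty$. For large $s$, \eqref{carl} follows from \eqref{step1}, \eqref{step2} and \eqref{step3}.
\end{proof}

\section{Null controllability for the linear system}\label{sec3}

We now control \eqref{lin} when the right-hand side decays fast as $t\to T$. We fix $s=s_0$ and replace $\rho$ by
$$
\gamma(t)=\exp\bigl(-s(e^{2\lambda}-1)(T-t)^{-4}\bigr),
$$
which equals $\rho$ on $[3T/4,T]$ and is positive at $t=0$.

\begin{proposition}
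Every $\varphi\in\cW$ satisfies
\begin{equation}\label{obs}
\|\gamma\varphi\|_{L^2(H^2(D))}\le C\bigl(\|\gamma^{4/5}\cA^*\varphi\|_{L^2(\cH)}+\|\gamma^{4/5}\varphi\|_{L^2(\omega_0\times(0,T))}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{compare}, all the weights on the right of \eqref{carl} are at most $C\gamma^{4/5}$. This bounds the part of the left-hand side of \eqref{obs} where $t>3T/4$. For the rest, apply \eqref{reg} to $\zeta_1(t)\varphi$, where $\zeta_1=1$ on $[0,3T/4]$ and $\zeta_1=0$ on $[7T/8,T]$. The term containing $\zeta_1'$ has just been estimated.
\end{proof}

The problem \eqref{stefan} is quasilinear, so we need spaces of maximal regularity. For $r\ge0$, let $E^r$ consist of the restrictions to $\{t<T\}$ of the functions in
$$
H^{r/2}(\R;L^2(D))\cap L^2(\R;H^r(D))
$$
that vanish for $t<0$. Let $Y^r$ be the analogous space on $\Gamma$. For integers $j\ge0$, we set
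\begin{align*}
Z^j&=\{z:\ z,\nabla z,\nabla^2z\in Y^{2j+3/2},\ z_t\in Y^{2j+1/2}\},\\
\bE^j&=\{(u,z)\in E^{2j+2}\times Z^j:\ \partial_nu=0\text{ on }\partial\Omega\},\\
\bF^j&=\{(f,p,q):\ f\in E^{2j},\ p\in Y^{2j+1/2},\ q_\pm\in Y^{2j+3/2}\}.
\end{align*}
Observe that $Z^j\subset Y^{2j+5/2}$. By Lemma \ref{maxreg}, $\cA:\bE^j\to\bF^j$ is an isomorphism. For any of these spaces $\mathbb G$ and $\beta>0$, the norm of $U$ in $\gamma^\beta\mathbb G$ is $\|\gamma^{-\beta}U\|_{\mathbb G}$.

\begin{proposition}\label{control}
There is a bounded linear map $F\mapsto(U,v)$ from $\gamma\bF^m$ to $\gamma^{2/3}\bE^m\times\gamma^{2/3}E^{2m}$ such that $v$ is supported in $\omega_1\times[0,T]$ and
$$
\cA U=F+(v,0,0).
$$
\end{proposition}

\begin{proof}
\textbf{Step 1.} \textit{A control in $L^2$.}

Let $F=(f,p,q)$ and let $G(\varphi)$ be the right-hand side of \eqref{green}. By the trace theorem,
$$
|G(\varphi)|\le C\|F\|_{\gamma\bF^m}\|\gamma\varphi\|_{L^2(H^2(D))}.
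$$
By \eqref{obs}, $G$ defines a bounded linear form on the subspace
$$
\{(\gamma^{4/5}\cA^*\varphi,\gamma^{4/5}\varphi|_{\omega_0}):\varphi\in\cW,\ \varphi(T)=0\}\subset L^2(\cH)\times L^2(\omega_0\times(0,T)).
$$
We extend it by continuity to the closure and by zero to the orthogonal complement. This yields $(u,z,v_0)$, depending linearly and continuously on $F$, such that
\begin{equation}\label{weak}
\gamma^{-4/5}(u,z,v_0)\in L^2(Q)\times L^2(H^1(\Gamma))\times L^2(\omega_0\times(0,T))
\end{equation}
and such that \eqref{green} holds, with $f+v_01_{\omega_0}$ in place of $f$, for all these $\varphi$. The solution in $\bE^0$ of \eqref{lin} with data $(f+v_01_{\omega_0},p,q)$ satisfies the same identity. Since $\cA^*$ is onto, this solution is $(u,z)$.

\medskip
\textbf{Step 2.} \textit{Weighted regularity.}

For $0<\beta<4/5$, on any interval $(0,T')$ with $T'<T$ we have
\begin{equation}\label{weighted}
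\cA\bigl(\gamma^{-\beta}(u,z)\bigr)=\gamma^{-\beta}(f+v_01_{\omega_0},p,q)+(\gamma^{-\beta})'(cu,z,0).
\end{equation}
If $\beta<\beta'$, then $\gamma^{-\beta}$ and $(\gamma^{-\beta})'$ are products of $\gamma^{-\beta'}$ with functions in $C^\infty([0,T])$. So, by \eqref{weak}, the right-hand side of \eqref{weighted} is admissible in Lemma \ref{maxreg}(i) on the whole of $(0,T)$. Uniqueness on each $(0,T')$ shows that $\gamma^{-\beta}(u,z)\in E^2\times Y^2$ for all $\beta<4/5$. The right-hand side of \eqref{weighted} then lies in $\bF^0$, so that $\gamma^{-\beta}(u,z)\in\bE^0$ for all $\beta<4/5$.

We claim that, for $0\le j\le m$, for all $\beta<4/5$ and for all $\chi\in C_c^\infty(\omega_1)$ equal to $1$ near $\overline{\omega_0}$,
\begin{equation}\label{claim}
\gamma^{-\beta}((1-\chi)u,z)\in\bE^j .
\end{equation}
This is known for $j=0$. Assume it for $j-1$. In $\omega_1\setminus\overline{\omega_0}$ the operator $\cL$ is $c\partial_t-k\Delta$, and $\cL(\gamma^{-\beta}u)$ belongs to $E^{2j}$ locally in this set. By interior regularity for the heat equation, $\gamma^{-\beta}u$ belongs to $E^{2j+2}$ locally in the same set. In particular $\gamma^{-\beta}[\cL,\chi]u\in E^{2j}$. The image of the pair \eqref{claim} under $\cA$ is
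$$
\gamma^{-\beta}\bigl((1-\chi)f-[\cL,\chi]u,\,p,\,q\bigr)+(\gamma^{-\beta})'\bigl(c(1-\chi)u,\,z,\,0\bigr).
$$
It lies in $\bF^j$ by the induction hypothesis and the inclusion $Z^{j-1}\subset Y^{2j+1/2}$. Lemma \ref{maxreg} now gives \eqref{claim}. At each stage the norm is at most $C\|F\|_{\gamma\bF^m}$.

\medskip
\textbf{Step 3.} \textit{A regular control.}

As in \cite{GP}, we cut the state off in the control region. Fix $\chi$ as above and set
$$
U=((1-\chi)u,z),\qquad v=-\chi f-[\cL,\chi]u .
$$
Then $\cA U=F+(v,0,0)$, and Step 2 with $\beta=2/3$ gives the required bounds.
\end{proof}

\section{Exact controllability to trajectories}\label{sec4}

In this section we deduce Theorem \ref{main} from Proposition \ref{control} by a contraction argument. We start by identifying the linearized operator. Put $\hat U=(\hat\Theta,\hat h)$, $\hat\nu=\nu_{\hat h}$ and
$$
\cT(w,\xi)=\bigl(w-(\xi\circ\pi)\,X\cdot(\nabla\hat\theta\circ\Phi_{\hat h}),\ (\nu\cdot\hat\nu)\,\xi\bigr).
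$$
Since $\nu\cdot\hat\nu>0$ and $Z^m\subset Y^{2m+2}$, the map $\cT$ is an automorphism of $\bE^m$. It commutes with multiplication by functions of time.

\begin{lemma}\label{linearization}
The derivative of $\cF$ at $\hat U$ is $\cA\cT$, with $\cA$ of the form \eqref{lin}.
\end{lemma}

\begin{proof}
It is enough to consider a smooth variation $(w,\xi)$ of $(\Theta,h)$. Let $(u,z)=\cT(w,\xi)$. Then $u=\dot\theta\circ\Phi_{\hat h}$, where $\dot\theta$ is the variation of $\theta=\Theta\circ\Phi_h^{-1}$. We have $\cF_1=(c\theta_t-k\Delta\theta)\circ\Phi_h$, and $c\hat\theta_t-k\Delta\hat\theta$ vanishes identically. So the variation of $\cF_1$ is
$$
(c\dot\theta_t-k\Delta\dot\theta)\circ\Phi_{\hat h}=\cL u,\qquad\text{with } b=-c\,(\Phi_{\hat h}')^{-1}\partial_t\Phi_{\hat h}.
$$
The coefficients of $\cF_2$ involve only $h$ and $\nabla h$. Its variation is therefore $z_t-Ju$ plus a first order tangential operator applied to $z$.

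Finally, a point of the interface is displaced by $\xi\nu=z\hat\nu+\mathbf t$, with $\mathbf t$ tangent to $\hat\Gamma(t)$. Let $\mathrm{II}$ be the second fundamental form of $\hat\Gamma(t)$. The variation of $\cF_3^\pm$ is
$$
u_\pm+z\,\partial_{\hat\nu}\hat\theta_\pm-\sigma(\Delta_\Gamma z+|\mathrm{II}|^2z)+\mathbf t\cdot\nabla(\hat\theta_\pm+\sigma\hat\kappa).
$$
The last term is zero by the Gibbs--Thomson law. Thus $a_\pm=\partial_{\hat\nu}\hat\theta_\pm-\sigma|\mathrm{II}|^2-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} \textit{Lifting of the initial data.}

Let $\zeta_2$ be smooth, equal to $1$ near $t=0$ and to $0$ for $t\ge T/2$, and set
$$
W^0=\zeta_2(t)\sum_{j=0}^m\frac{t^j}{j!}\bigl((\Theta_j,h_j)-\partial_t^j\hat U(0)\bigr).
$$
Let $\varepsilon$ be the left-hand side of \eqref{small}. The pairs $(\Theta_j,h_j)$ are smooth functions of finitely many derivatives of $(\Theta_0,h_0)$ and of their traces. The same functions give $\partial_t^j\hat U(0)$ from $\hat U(0)$. Hence $\|W^0\|_{C^{2m+4}}\le C\varepsilon$ if $K$ is large enough in terms of $m$.

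By compatibility, $W^0$ satisfies the Neumann condition on $\partial\Omega$. The residual $F^0=\cF(\hat U+W^0)$ vanishes for $t\ge T/2$ and is $O(\varepsilon)$ in $C^{2m+2}$. At $t=0$, the time derivatives of its first two components vanish up to order $m-1$ by construction. Those of the third vanish up to order $m$ by compatibility. The three components of $\bF^m$ require $m$, $m+\frac14$ and $m+\frac34$ derivatives in time. So the extension of $F^0$ by zero to $t<0$ satisfies
\begin{equation}\label{residual}
\|F^0\|_{\gamma\bF^m}\le C\varepsilon .
\end{equation}

\textbf{Step 2.} \textit{The nonlinear terms.}

Write $\cF(\hat U+W)=\cA\cT W+\cN(W)$, with $W=(w,\xi)$. Let $\mathbf j_iW$ be the list of quantities on which $\cN_i$ depends. If $W\in\bE^m$, then:
\begin{itemize}
\item $\mathbf j_1W$ consists of $\nabla w$, $\nabla^2w$ and the derivatives $\partial_t$, $\nabla$, $\nabla^2$ of $(\xi\circ\pi)X$, all in $E^{2m}$;
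\item $\mathbf j_2W$ consists of $\nabla w_\pm|_\Gamma$, $\xi_t$, $\xi$, $\nabla\xi$, all in $Y^{2m+1/2}$;
\item $\mathbf j_3W$ consists of $\xi$, $\nabla\xi$, $\nabla^2\xi$, all in $Y^{2m+3/2}$.
\end{itemize}
Because $2m>(N+2)/2$, these three spaces are Banach algebras of continuous functions. Functions of class $C^{2m+2}$ act on them as bounded multipliers.

The expressions \eqref{defF} are built from sums, products, inverses and square roots. They are holomorphic in $\mathbf j_iW$ on a fixed complex neighborhood of $0$, and smooth in $(x,t)$. By Cauchy's estimates,
$$
\cN_i(W)=\sum_{|\mu|\ge2}\Psi_{i,\mu}(x,t)\,(\mathbf j_iW)^\mu,\qquad\|\Psi_{i,\mu}\|_{C^{2m+2}}\le C^{|\mu|}.
$$
Let $\|\cdot\|$ denote the norm of $\gamma^{2/3}\bE^m$. The norm of $\gamma^{-1/2}\mathbf j_iW$ in the corresponding algebra is at most $C\|W\|$; the gap between $2/3$ and $1/2$ takes care of the time derivative of the weight. Also $\|\gamma^{-1/2}\mathbf j_iW^0\|_{C^{2m+2}}\le C\varepsilon$.

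Expand $\cN(W^0+W)-\cN(W^0+W')$ into products. Each product contains a factor from $\mathbf j_i(W-W')$ and at least one more factor from $\mathbf j_iW^0$, $\mathbf j_iW$ or $\mathbf j_iW'$. Dividing each of these two factors by $\gamma^{1/2}$ and summing the series, we find
\begin{equation}\label{quadratic}
\|\cN(W^0+W)-\cN(W^0+W')\|_{\gamma\bF^m}\le C(\varepsilon+\|W\|+\|W'\|)\,\|W-W'\|,
\end{equation}
provided $\varepsilon$, $\|W\|$ and $\|W'\|$ are small.

\medskip
\textbf{Step 3.} \textit{Conclusion.}

Given a small $W\in\gamma^{2/3}\bE^m$, let $(U,v)$ be the pair that Proposition \ref{control} associates with
$$
F=-F^0-\cN(W^0+W)+\cN(W^0).
$$
By \eqref{residual} and \eqref{quadratic}, if $\delta$ is small, the map $W\mapsto\cT^{-1}U$ is a contraction of a ball of radius $C\varepsilon$. Its fixed point satisfies
$$
\cF(\hat U+W^0+W)=F^0+\cA\cT W+\cN(W^0+W)-\cN(W^0)=(v,0,0).
$$
The pair $(\Theta,h)=\hat U+W^0+W$ takes the initial value $(\Theta_0,h_0)$ and satisfies the condition on $\partial\Omega$. The functions $\Theta_t$, $\nabla^2\Theta$, $h_t$, $\nabla^2h$ and $v$ are continuous. Since $\Phi_h$ is the identity on $\omega_1$, we obtain a classical solution $(\Theta\circ\Phi_h^{-1},\Gamma_h)$ of \eqref{stefan} with control $v$. Both $W^0+W$ and $v$ are uniformly $O(\varepsilon)$. At $t=T$ they vanish, as do the derivatives of $W^0+W$ listed above. This proves \eqref{goal}. It also shows that, if $T$ was shortened, the solution can be continued by the trajectory.
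\end{proof}

\section{Lack of controllability without surface tension}\label{sec5}

We return to the physical variables and integrate the equation in time, as in Duvaut's treatment of the Stefan problem \cite{Du}.

\begin{proof}[Proof of Theorem \ref{negative}]
Let $O_1,\dots,O_l$ be the components of $\Omega\setminus\overline D$. Take a tubular neighborhood of $\Gamma$ disjoint from $\overline\omega\cup\partial\Omega$, and let $O_i'$ be the union of $O_i$ with the components of this neighborhood that meet it. The sets $O_i'$ are open, connected, pairwise disjoint and disjoint from $\overline\omega$. Choose closed balls $B_i\subset O_i'\cap D$, and a smooth $\psi\geq0$ supported in their union, with positive integral on each of them.

Extend $\theta$ by zero outside $D(t)$. Since $\theta=0$ on $\Gamma(t)$, for $\phi\in C_c^\infty(\Omega)$ we have
$$
\frac d{dt}\int_\Omega c\theta\phi=\int_\Omega k\theta\Delta\phi+\int_{\Gamma(t)}\phi\,J\theta+\int_{\omega\cap D(t)}v\phi,\qquad\frac d{dt}\int_{\Omega_-(t)}\phi=\int_{\Gamma(t)}\phi\,V .
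$$
As $V=J\theta$, it follows that
$$
\partial_t\bigl(c\theta-1_{\Omega_-(t)}\bigr)=k\Delta\theta\quad\text{in }\mathcal D'(\Omega\setminus\overline\omega),
$$
and the same holds for the trajectory. Suppose that \eqref{goal} is true, and set $P=k\int_0^T(\theta-\hat\theta)\,dt$. Subtracting the two equations and integrating in time gives
$$
-\Delta P=c\,\varepsilon\psi\quad\text{in }\Omega\setminus\overline\omega .
$$
By assumption, $P$ vanishes on a nonempty open subset of some $O_i$. It is harmonic in $O_i'\setminus B_i$, which is connected because $N\ge2$. Hence $P=0$ in $O_i'\setminus B_i$. Testing with $\phi\in C_c^\infty(O_i')$ equal to $1$ near $B_i$, we get $c\,\varepsilon\int_{B_i}\psi=0$, a contradiction.
\end{proof}

\appendix
\section{Some technical results}

We use the Carleman inequality of Fursikov and Imanuvilov \cite[Chapter I]{FI} for parabolic operators with smooth coefficients depending on $(x,t)$; see \cite{IPY} for weights with a general power of $\ell$. In the notation \eqref{weights}, it gives the following.

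\begin{lemma}\label{classical}
There is $\lambda_0$ such that, for each $\lambda\ge\lambda_0$, one can find $s_1$ and $C$ with the following property. If $s\ge s_1$, if $O$ is a component of $D$, and if $y\in L^2(H^2(O)\cap H^1_0(O))\cap H^1(L^2(O))$, then
$$
\|\tau^{3/2}e^{s\alpha}y\|_{L^2(O\times(0,T))}\le C\|e^{s\alpha}\cL^*y\|_{L^2(O\times(0,T))}+C\|\tau^{3/2}e^{s\alpha}y\|_{L^2((\omega_0\cap O)\times(0,T))}.
$$
\end{lemma}

We also use these standard facts; see \cite{LM} for anisotropic spaces and elliptic regularity.
\begin{itemize}
\item A space derivative maps $E^{r+1}$ to $E^r$ and $\partial_t$ maps $E^{r+2}$ to $E^r$. The same holds for the spaces $Y^r$.
\item The trace maps $E^r$ to $Y^{r-1/2}$ for $r>1/2$. The pairs $(u_\pm,\partial_nu_\pm)\in Y^{3/2}\times Y^{1/2}$ have a bounded lifting $u\in E^2$ supported in the collar.
\item For integers $i\ge0$, weak solutions of the Neumann or transmission problem with $\partial_nu=0$ on $\partial\Omega$ satisfy, uniformly in $t$,
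\begin{equation}\label{elliptic}
\begin{aligned}
\|u\|_{H^{i+2}(D)}\le C\bigl(&\|k\Delta_gu-b\cdot\nabla u\|_{H^i(D)}+\|Ju\|_{H^{i+1/2}(\Gamma)}\\
&+\|u_+-u_-\|_{H^{i+3/2}(\Gamma)}+\|u\|_{H^1(D)}\bigr).
\end{aligned}
\end{equation}
The jump term is absent when there is one phase.
\item $\Lambda^{-1}:H^r(\Gamma)\to H^{r+2}(\Gamma)$ depends smoothly on $t$. Hence $\Lambda z\in Y^r$ implies $z,\nabla z,\nabla^2z\in Y^r$.
\end{itemize}

Maximal $L^p$ regularity for linearized Stefan problems is established in \cite{EPS,DPZ}. We give direct proofs of the Hilbert space statements needed here.

\begin{lemma}\label{base}
Let $(R_1,R_2)(t):\mathcal V\cap H^{7/4}(D)\to\cH$ be bounded operators, depending continuously on $t\in[0,T]$. For $(f_1,f_2)\in L^2(\cH)$, the problem
\begin{equation}\label{model}
cu_t-k\Delta_gu+R_1u=f_1\ \text{in }Q,\qquad u_t+\Lambda Ju+R_2u=f_2\ \text{on }\Sigma,\qquad u(0)=0,
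\end{equation}
has a unique solution $u\in\cW$, and $\|u\|_\cW\le C\|(f_1,f_2)\|_{L^2(\cH)}$. In particular, $\cA^*$ is an isomorphism from $\{\varphi\in\cW:\varphi(T)=0\}$ onto $L^2(\cH)$.
\end{lemma}

\begin{proof}
Suppose first that $R_1=0$ and $R_2=0$. The symmetric forms
$$
(u,w)_t=\int_Dc\,uw+\int_\Gamma(\Lambda^{-1}u)\,w,\qquad\mathfrak a_t(u,w)=\int_Dk\,g(\nabla_gu,\nabla_gw)
$$
are smooth in $t$. The first is an equivalent inner product on $\cH$, and $|(\partial_t\mathfrak a_t)(u,u)|\le C\mathfrak a_t(u,u)$. The weak form of \eqref{model} is
$$
(u_t,w)_t+\mathfrak a_t(u,w)=((f_1,f_2),w)_t\qquad\text{for all }w\in\mathcal V .
$$
Testing Galerkin approximations with their time derivative and using Gronwall's lemma, we obtain a solution in $H^1(\cH)\cap L^\infty(\mathcal V)$, with the corresponding bound. Testing with $u$ gives uniqueness. This solution satisfies
$$
k\Delta_gu=cu_t-f_1\in L^2(Q),\qquad Ju=\Lambda^{-1}(f_2-u_t)\in L^2(H^1(\Gamma)),\qquad \partial_nu|_{\partial\Omega}=0.
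$$
So $u\in\cW$ by \eqref{elliptic}. The estimate holds on every interval $(0,t)$, with a constant independent of $t\le T$.

In the general case, we move $R_1u$ and $R_2u$ to the right and use $\|u\|_{H^{7/4}}\le\epsilon\|u\|_{H^2}+C_\epsilon\|u\|_{L^2}$. Any solution in $\cW$ then satisfies
$$
\|u(t)\|_{L^2(D)}^2+\|u\|_{\cW(0,t)}^2\le C\|(f_1,f_2)\|^2_{L^2(\cH)}+C\int_0^t\|u\|_{L^2(D)}^2 .
$$
Gronwall's lemma gives the a priori estimate, and the method of continuity gives existence.

Finally, with $b_1=\sum_\pm g(b,n)_\pm$, we have
$$
-\cB\varphi=-\varphi_t+\Lambda J\varphi+\Bigl(B'\varphi+\Lambda(b_1\varphi)+\sum_\pm a_\pm N_\pm\varphi\Bigr).
$$
The operator in parentheses is bounded from $\mathcal V\cap H^{7/4}(D)$ to $H^{-1}(\Gamma)$. So \eqref{adj} takes the form \eqref{model} when time is reversed.
\end{proof}

\begin{lemma}\label{maxreg}
\textup{(i)} For $f\in L^2(Q)$, $p\in Y^{1/2}+L^2(H^1(\Gamma))$ and $q_\pm\in Y^{3/2}$, system \eqref{lin} has a unique solution in $E^2\times Y^2$. It depends continuously on the data and satisfies \eqref{green} for all $\varphi\in\cW$ with $\varphi(T)=0$.

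\textup{(ii)} For every $j\ge0$, $\cA:\bE^j\to\bF^j$ is an isomorphism.
\end{lemma}

\begin{proof}
(i) Let $(u,z)\in E^2\times Y^2$ be a solution. Both $u$ and $\varphi$ lie in $L^2(H^2(D))\cap H^1(L^2(D))$, and both $z$ and $\varphi|_\Gamma$ lie in $L^2(H^1(\Gamma))\cap H^1(H^{-1}(\Gamma))$. We may therefore integrate by parts:
\begin{align*}
\iint_Qf\varphi&=\iint_Qu\,\cL^*\varphi-\iint_\Sigma\varphi\,Ju+\sum_\pm\iint_\Sigma u_\pm N_\pm\varphi,\\
\iint_\Sigma p\varphi&=\iint_\Sigma z(-\varphi_t+B'\varphi)-\iint_\Sigma\varphi\,Ju .
\end{align*}
Subtracting and inserting $u_\pm=q_\pm-(\Lambda+a_\pm)z$ gives \eqref{green}. Uniqueness follows, because $\cA^*$ is onto.

For existence, we subtract a lifting from $u$ and reduce to $q=0$ and $p\in L^2(H^1(\Gamma))$. Let $a$ be smooth in each phase and supported in the collar, with traces $a_\pm$. In terms of $y=u+a\,z\circ\pi$, the system becomes
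\begin{equation}\label{reduced}
\cL y=f+c\,a\,z_t\circ\pi+B_2z,\qquad z_t=Jy+B_1z+p,\qquad y_\pm=-\Lambda z,
\end{equation}
where $B_1$ is tangential of order one and $B_2(t):H^2(\Gamma)\to L^2(D)$ is bounded. Differentiating the third equation in time and using the second, we get
$$
\cL y-c\,a\,(Jy+B_1z)\circ\pi-B_2z=f+c\,a\,p\circ\pi,\qquad y_t+\Lambda Jy+(\Lambda B_1+\Lambda_t)z=-\Lambda p .
$$
With $z=-\Lambda^{-1}y|_\Gamma$, this is a problem of the form \eqref{model}. Let $y\in\cW$ be its solution. Then $y\in E^2$ and $z\in Y^2$, and reversing the computation gives \eqref{reduced}.

(ii) The operator is bounded, and it is injective by (i). For data in $\bF^0$, the solution given by (i) has $\Lambda z\in Y^{3/2}$ by the third equation of \eqref{lin}, and then $z_t\in Y^{1/2}$ by the second. This settles the case $j=0$.

Assume the result for $j-1$. Let $F\in\bF^j$ and $U=(u,z)=\cA^{-1}F\in\bE^{j-1}$. Extend the coefficients smoothly to $t<0$ and let $\delta_\epsilon$ be the backward difference quotient in time. Then
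$$
\cA\,\delta_\epsilon U=\delta_\epsilon F-(\delta_\epsilon\cA)\,U(\cdot-\epsilon),
$$
where $\delta_\epsilon\cA$ is obtained by taking difference quotients of the coefficients. The right-hand side is bounded in $\bF^{j-1}$ as $\epsilon\to0$. Hence $U_t\in\bE^{j-1}$. In particular,
$$
u_t\in E^{2j},\qquad z_t\in L^2(H^{2j+3/2}(\Gamma)),\qquad z\in Y^{2j+3/2}.
$$
The equations now show that
$$
k\Delta_gu-b\cdot\nabla u\in L^2(H^{2j}(D)),\quad Ju\in L^2(H^{2j+1/2}(\Gamma)),\quad u_+-u_-\in L^2(H^{2j+3/2}(\Gamma)).
$$
By \eqref{elliptic}, $u\in L^2(H^{2j+2}(D))$, and so $u\in E^{2j+2}$. The third and second equations of \eqref{lin} give in turn $\Lambda z\in Y^{2j+3/2}$ and $z_t\in Y^{2j+1/2}$. Thus $U\in\bE^j$, and the open mapping theorem ends the proof.
\end{proof}

\end{document}
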